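\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newcommand{\U}{\mathcal U}
\newcommand{\A}{\mathcal A}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Hc}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\B}{\mathfrak B}
\newcommand{\vt}{\mathbin{\bar\otimes}}

\begin{document}

\title{3-handles, solidity and the Haagerup property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a non Gamma II$_1$ factor which has the Haagerup property, is solid and Connes embeddable, and in whose ultrapower any two unitaries are joined by three sequentially commuting Haar unitaries. We also prove that every solid II$_1$ factor is $\omega$-solid.
\end{abstract}

\maketitle

We show in this note that the exotic ultrapower behaviour found in \cite{CIKE23} occurs in a factor with the main softness properties of $L(\mathbb F_2)$. The factor of \cite{CIKE23} and the 3-handle factor of \cite{GKEP25} are non Gamma and have a single orbit for the sequential commutation relation of \cite{KEP25}. Both are built on a property (T) factor. Property (T) subalgebras were eliminated in \cite{GJKEP26}, and many non Gamma factors have since been distinguished by other means in \cite{Pet26}. Problem 25 of \cite{KE26} asks whether one can have a single orbit with no diffuse relative (T) subalgebra, and even with the Haagerup property. We answer both questions positively with a non Gamma factor that is moreover solid and Connes embeddable (Theorem \ref{B}). We also prove that solidity always implies $\omega$-solidity (Theorem \ref{A}). This is Problem 44 of \cite{KE26}, and goes back to Proposition 7 of \cite{Oza04}.

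The difficulty with the Haagerup property is that a handle is attached to two subalgebras in arbitrary position, and a compact deformation cannot in general fix both. The new point is that it suffices to leave both \emph{invariant}. One then dilates the deformation by a semicircular element that commutes with the ends of the handle. Solidity comes from letting the middle of the handle commute with the ends only approximately.

All von Neumann algebras are tracial, with separable predual unless they are ultraproducts, and $\U$ is a free ultrafilter on $\mathbb N$. A \emph{Markov map} is a normal, unital, trace preserving, completely positive map that is self-adjoint on $L^2$. It is \emph{compact} if it is compact on $L^2$. We also write $\tau$ for $x\mapsto\tau(x)1$. An $N$-bimodule is \emph{coarse} if it embeds in a multiple of $L^2(N)\otimes L^2(N)$. Two standard tools are used throughout.

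First, a Markov map $\eta$ on $N$ has a tracial semicircular extension $\Phi(N,\eta)$, generated by $N$ and a self-adjoint element $S$ \cite{Shl99}. Its $L^2$-space is $\bigoplus_{j\ge0}H^{\otimes_Nj}$, where $H=\overline{NSN}$ and
\[\langle xSy,x'Sy'\rangle=\tau(y'^*\eta(x'^*x)y).\]
The element $S$ acts as the creation operator $v\mapsto S\otimes v$ plus its adjoint.

Second, for a tuple $x=(x_1,\dots,x_k)$ put $\nu(x)=\|\sum_jx_j\otimes\overline{x_j}\|_{\min}$. Applying a completely positive contraction to $x$ does not increase $\nu$, and
\begin{equation}\label{gap}
\Big|\sum_j\langle x_j\xi x_j^*,\xi\rangle\Big|\le\nu(x)\|\xi\|^2\quad\text{for $\xi$ in a coarse bimodule.}
\end{equation}
If $x$ lies in an amenable algebra with unit $q$, then $\nu(x)\ge\sum_j\|x_j\|_2^2/\tau(q)$. A \emph{gap tuple} is a $k$-tuple $u$ of unitaries with $\nu(u)<k$. Every nonamenable algebra has a direct summand containing a gap tuple \cite[Lemma 2.2]{Haa85}.

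\subsection*{The construction}
Let $F$ be the free group on $t_1,t_2$. Its Cayley tree has edges $\{g,gt_i\}$. For von Neumann subalgebras $A_1,A_2\subset N$ put
\[P=P(N,A_1,A_2)=\big(N*_{A_1}(A_1\vt L\langle t_1\rangle)\big)*_{A_2}(A_2\vt L\langle t_2\rangle).\]
This is an iterated HNN extension, with the following normal form (see \cite{FV12}). A word
\[x=x_0t_{i_1}^{\epsilon_1}x_1\cdots t_{i_k}^{\epsilon_k}x_k\qquad(x_j\in N,\ \epsilon_j=\pm1)\]
traces out the walk $g_j=t_{i_1}^{\epsilon_1}\cdots t_{i_j}^{\epsilon_j}$ from $g_0=e$. The walk \emph{backtracks} at $j$ if $g_{j-1}=g_{j+1}$, and $x$ is \emph{reduced} if $E_{A_{i_j}}(x_j)=0$ at every backtrack. Each word is a linear combination of reduced words whose walks arise from its own by deleting backtracks. Reduced words with different walks are orthogonal. For two with the same walk,
\begin{equation}\label{ip}
\langle x,y\rangle=\tau(y_k^*a_kx_k),\qquad a_0=1,\quad a_j=E_{A_{i_j}}(y_{j-1}^*a_{j-1}x_{j-1}).
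\end{equation}
Thus $L^2(P)=\bigoplus_\gamma L^2_\gamma$, summed over the walks $\gamma$ from $e$.

For a subtree $K$, let $C_K$ be generated by the algebras $gNg^{-1}$, $g\in K$. Write $C$ for the algebra of the whole tree. A word with a closed walk equals $\prod_jg_jx_jg_j^{-1}$. So if $e\in K$, then $L^2(C_K)$ is the sum of the $L^2_\gamma$ over the closed walks in $K$. In particular $P=C\rtimes F$.

For $0<\rho\le1$, let $\Hc$ be the real Hilbert space spanned by vectors $\xi_g$, $g\in F$, with $\langle\xi_g,\xi_h\rangle=\rho^{|g^{-1}h|}$ \cite{Haa79}. Let $\Gamma(\Hc)$ be its free Gaussian algebra, with semicircular generators $s(\xi)$ and the action $g\cdot s(\xi_h)=s(\xi_{gh})$. For finite dimensional $A_1,A_2$ define
\[\Omega=\Omega(N,A_1,A_2,\rho)=(C*\Gamma(\Hc))\rtimes F,\qquad s=s(\xi_e).\]
It is generated by $N,t_1,t_2,s$, and
\begin{equation}\label{handle}
[A_i,t_i]=0,\qquad\|[t_i,s]\|_2^2=2(1-\rho).
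\end{equation}
For $\rho=1$ we get $P*_{L(F)}(L(F)\vt L(\mathbb Z))$, which is the handle of \cite{GKEP25}.

Start with $G=(\bigoplus_{\mathbb N}\mathbb Z/2)*\mathbb Z$, $M_1=L(G)\cong L(\mathbb F_2)$ and $\B_1=C_r^*(G)$. Let $Z_k\subset\B_1$ be the algebra of $(\mathbb Z/2)^k$. Once $M_n$ and a weakly dense C$^*$-subalgebra $\B_n$ are defined, use Kaplansky's theorem to choose countably many unitaries of $\B_n$ that are $\|\cdot\|_2$-dense in the unitary group of $M_n$. At step $n$ take two unitaries $w,w'$ chosen so far and an integer $k$, and set
\[M_{n+1}=\Omega\big(M_n,\,wZ_kw^*,\,w'Z_kw'^*,\,\tfrac n{n+1}\big),\qquad\B_{n+1}=C^*(\B_n,t_1,t_2,s).\]
We arrange the steps so that every triple $(w,w',k)$ is used infinitely often. Let $M$ be the inductive limit.

\subsection*{Showing that $M$ is a non Gamma II$_1$ factor}
We use coarse bimodules in place of property (T), in the spirit of \cite{GJKEP26}.

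\begin{lem}\label{coarse}
$L^2(M)\ominus L^2(M_n)$ is a coarse $M_n$-bimodule.
\end{lem}

\begin{proof}
It suffices to show that $L^2(\Omega)\ominus L^2(N)$ is a coarse $N$-bimodule. If $\gamma$ has positive length, \eqref{ip} gives $L^2_\gamma\cong L^2(N)\otimes_A\K\otimes_{A'}L^2(N)$ with $A,A'\in\{A_1,A_2\}$. This is coarse because $A$ and $A'$ are finite dimensional. By freeness, $L^2(\Omega)\ominus L^2(P)$ is a sum of spaces $(L^2(C)\otimes\K\otimes L^2(C))g$ with $g\in F$. On these, $N$ acts on the left through the first leg, and on the right through $gNg^{-1}$ in the last leg. They are coarse too.
\end{proof}

Apply \eqref{gap} to a gap tuple in $M_1$. It gives $M_1'\cap M^\U=M_1'\cap M_1^\U=\mathbb C$. Hence $M$ and all the $M_n$ are non Gamma II$_1$ factors.

\subsection*{Showing that $M$ has the Haagerup property}
The induction needs convergence in operator norm. Let $\B\subset N$ be a weakly dense unital C$^*$-subalgebra. Call $(N,\B)$ a \emph{Haagerup pair} if there are compact Markov maps $\varphi_n$ on $N$ with $\|\varphi_n(x)-x\|\to0$ for all $x\in\B$. The group $G$ has the Haagerup property, so Fourier multipliers show that $(M_1,\B_1)$ is such a pair.

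Fix a Haagerup pair $(N,\B)$ and finite dimensional unital subalgebras $A_1,A_2\subset\B$.

\begin{lem}\label{correct}
The $\varphi_n$ can be chosen so that $\varphi_n(A_i)\subset A_i$ for $i=1,2$, and $\varphi_n-\varepsilon_n\tau$ is completely positive for some $\varepsilon_n>0$.
\end{lem}

\begin{proof}
Let $b_1,\dots,b_d$ be a self-adjoint orthonormal basis of $(A_1+A_2)\ominus\mathbb C$, and let $q(x)=\sum_j\tau(xb_j)b_j$. The map $\psi_n=q+(1-q)\varphi_n(1-q)$ is compact, self-adjoint, and equal to the identity on $A_1+A_2$. We have
\[\psi_n-\varphi_n=(q\varphi_nq-q)-(\varphi_nq-q)-(q\varphi_n-q).\]
Since $\|\varphi_n(b_j)-b_j\|\to0$, this is a finite sum of maps $x\mapsto\tau(xa)b$ with $a,b$ self-adjoint and $\sum\|a\|\|b\|\to0$. Each map $x\mapsto\|a\|\|b\|\tau(x)+\tau(xa)b$ is completely positive, because
\[2(\|a\|\|b\|+a\otimes b)=(\|a\|+a)\otimes(\|b\|+b)+(\|a\|-a)\otimes(\|b\|-b).\]
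So $\psi_n+\delta_n\tau$ is completely positive for some positive $\delta_n\to0$. Replace $\varphi_n$ by $(\psi_n+2\delta_n\tau)/(1+2\delta_n)$.
\end{proof}

The next lemma is the main step.

\begin{lem}\label{extend}
Let $\varphi$ be a compact Markov map on $N$ such that $\varphi(A_i)\subset A_i$ and $\varphi-\varepsilon\tau$ is completely positive for some $\varepsilon>0$. Then $\varphi$ extends to an $F$-equivariant Markov map $\Theta$ on $C$. It preserves $L^2_\gamma$ for every closed walk $\gamma$, and it is compact on $L^2(C_K)$ for every finite subtree $K\ni e$.
\end{lem}

\begin{proof}
\emph{The extension.} Let $\tilde N=\Phi(N,\varphi)$, with generator $S$ and $H=\overline{NSN}$. Put $\tilde A_i=(A_i\cup\{S\})''$. Since $\varphi(A_i)\subset A_i$, the span of $A_i$ and of the tensors $a_0S\otimes\cdots\otimes a_{j-1}Sa_j$ with entries in $A_i$ is invariant under $A_i$ and $S$. By induction on $j$, it is dense in $L^2(\tilde A_i)$. Therefore $E_{\tilde A_i}$ restricts to $E_{A_i}$ on $N$, and on $H$ it is the projection onto the finite dimensional space $\operatorname{span}A_iSA_i$.

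Reduced words of $P$ thus stay reduced in $\tilde P=P(\tilde N,\tilde A_1,\tilde A_2)$. So $P\subset\tilde P$, and $E_P$ restricts to $E_N$ on $\tilde N$. Define
\[\Theta(x)=E_P(SxS),\qquad x\in P.\]
This is a Markov map extending $\varphi$. It is $F$-bimodular because $S$ commutes with $t_1$ and $t_2$. If $x$ is reduced, then $SxS$ is reduced in $\tilde P$ with the same walk. Hence $\Theta$ preserves each $L^2_\gamma$, and it restricts to an equivariant map on $C$.

\emph{A product formula.} Fix a walk $\gamma$ of length $k$. Put $B_0=B_{k+1}=\mathbb C$ and $B_j=A_{i_j}$ for $1\le j\le k$, and let $H_j=\operatorname{span}B_jSB_j$. Let $X_j=L^2(N)\ominus B_j$ if $\gamma$ backtracks at $j$, and $X_j=L^2(N)$ otherwise. By \eqref{ip},
\[L^2_\gamma=X_0\otimes_{B_1}X_1\otimes_{B_2}\cdots\otimes_{B_k}X_k.\]
Applying \eqref{ip} in $\tilde P$ gives
\begin{equation}\label{rec}
\langle\Theta(x),y\rangle=\langle\zeta_kx_k,y_kS\rangle,\qquad\zeta_0=S,\quad\zeta_j=\operatorname{proj}_{H_j}(y_{j-1}^*\zeta_{j-1}x_{j-1}).
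\end{equation}
For $\zeta,\zeta'\in H_j$, both $E_N(\zeta^*\zeta')$ and $E_N(\zeta'\zeta^*)$ lie in $B_j$. So multiplication defines $B_j$--$B_{j+1}$ bimodular isometries
\[V_j:H_j\otimes_{B_j}X_j\to H,\qquad W_j:X_j\otimes_{B_{j+1}}H_{j+1}\to H.\]
The contraction $\beta_j=W_j^*V_j$ satisfies $\langle\beta_j(\zeta\otimes x),y\otimes\zeta'\rangle=\langle y^*\zeta x,\zeta'\rangle$. Since $H_0=H_{k+1}=\mathbb CS$, formula \eqref{rec} says that
\begin{equation}\label{prod}
\Theta|_{L^2_\gamma}=(1\otimes\beta_k)\cdots(1\otimes\beta_1\otimes1)(\beta_0\otimes1).
\end{equation}

\emph{Compactness.} For $\zeta=aSb$ and $\zeta'=a'Sb'$ we have
\[\langle y^*\zeta x,\zeta'\rangle=\langle a\,\varphi(bxb'^*)\,a'^*,y\rangle.\]
As $\varphi$ is compact and the $H_j$ are finite dimensional, each $\beta_j$ is compact. Cutting by spectral projections of $|\beta_j|$, approximate it in norm by a bimodular map of finite rank. The range of that map lies in $Y_j\otimes_{B_{j+1}}H_{j+1}$ for a finite dimensional bimodule $Y_j\subset X_j$. With these approximations, \eqref{prod} has range in $Y_0\otimes_{B_1}\cdots\otimes_{B_k}Y_k$. So $\Theta$ is compact on $L^2_\gamma$.

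We claim that $\|\beta_j\|<1$ at a backtrack, where $B_j=B_{j+1}=A$ and $X_j=X=L^2(N)\ominus A$. If not, compactness gives a nonzero vector in the ranges of both $V_j$ and $W_j$. It can be written
\[\sum_la_lSx_l=\sum_ly_lSa_l,\]
with $(a_l)$ a basis of $A$ and $x_l,y_l\in X$. Since $\varphi-\varepsilon\tau$ is completely positive, $xSy\mapsto x\otimes y$ is a bounded map from $H$ to $L^2(N)\otimes L^2(N)$. Hence $\sum a_l\otimes x_l=\sum y_l\otimes a_l$. The two sides lie in the orthogonal spaces $A\otimes X$ and $X\otimes A$, so all $x_l$ vanish, a contradiction.

At a backtrack $\beta_j$ depends only on $i_j\in\{1,2\}$. So there is $c<1$ with $\|\Theta|_{L^2_\gamma}\|\le c^{\,b}$, where $b$ is the number of backtracks of $\gamma$. A finite tree carries only finitely many walks with at most $b$ backtracks. Hence $\Theta$ is compact on $L^2(C_K)$.
\end{proof}

An equivariant map is not compact on all of $C$, so we must localize on the tree. We do this by percolation, which plays the role of the walls in \cite{CSV12}. Put $D=C*\Gamma(\Hc)$. For a subtree $K$ let $\Hc_K=\overline{\operatorname{span}}\{\xi_g:g\in K\}$ and $D_K=C_K*\Gamma(\Hc_K)$, so that $gD_Kg^{-1}=D_{gK}$.

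Let $f_e=\xi_e$. For $g\neq e$ let $f_g=\xi_g-\rho\xi_{g^-}$, where $g^-$ is the neighbour of $g$ closer to $e$. These vectors are pairwise orthogonal, and if $e\in K$ then $\{f_g:g\in K\}$ spans $\Hc_K$.

The space $L^2(\Omega)$ is spanned by vectors $v_1\cdots v_m\,g$ with $m\ge0$ and $g\in F$. Here the letters alternate between trace zero vectors in some $L^2_\gamma$ with $\gamma$ closed, and Fock tensors $f_{h_1}\otimes\cdots\otimes f_{h_l}$ with $l\geq1$. The \emph{support} of such a vector is the smallest subtree containing $e$, $g$, and all the walks $\gamma$ and vertices $h_i$ that occur. Let $\mathcal E_T$ be the closed span of those with support $T$. Then $L^2(\Omega)=\bigoplus_T\mathcal E_T$, and for every subtree $K\ni e$,
\begin{equation}\label{supp}
\bigoplus_{T\subset K}\mathcal E_T=\bigoplus_{g\in K}L^2(D_K)g.
\end{equation}

\begin{lem}\label{perc}
For $0<\lambda<1$, the operator $R_\lambda$ equal to $\lambda^{|T|-1}$ on $\mathcal E_T$ is a Markov map on $\Omega$.
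\end{lem}

\begin{proof}
Let $X$ be the probability space of Bernoulli bond percolation on the tree with parameter $\lambda$. Let $K(\omega)$ be the cluster of $e$. In $(L^\infty(X)\vt D)\rtimes F$, consider the elements $dg$ such that $d(\omega)\in D_{K(\omega)}$, and $d(\omega)=0$ unless $g\in K(\omega)$. They span a $*$-algebra, because $gK(g^{-1}\omega)=K(\omega)$ whenever $g\in K(\omega)$. Let $Q$ be its weak closure.

By \eqref{supp}, $E_Q$ multiplies a vector of $\mathcal E_T$ by the indicator of the event $T\subset K(\omega)$. This event has probability $\lambda^{|T|-1}$. So $R_\lambda=E_\Omega E_Q|_\Omega$.
\end{proof}

\begin{prop}\label{haag}
$(\Omega,C^*(\B,t_1,t_2,s))$ is a Haagerup pair.
\end{prop}

\begin{proof}
Take $\varphi_n$ from Lemma \ref{correct}, their extensions $\Theta_n$ from Lemma \ref{extend}, and $\lambda_n\uparrow1$. Let $O_n$ be the Markov map on $\Gamma(\Hc)$ equal to $\lambda_n^l$ on tensors of length $l$. The free product of $\lambda_n\Theta_n+(1-\lambda_n)\tau$ and $O_n$ is an equivariant Markov map on $D$ \cite{BD01}. It extends to a Markov map $\Lambda_n$ on $\Omega$ by $\Lambda_n(dg)=\Lambda_n(d)g$, and $\Lambda_n$ preserves each $\mathcal E_T$.

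For finite $T$, the two free factors of $\Lambda_n$ are compact on $L^2(C_T)$ and $L^2(\Gamma(\Hc_T))$. They have norm at most $\lambda_n$ on trace zero vectors. So $\Lambda_n$ is compact on $L^2(D_T)$, and hence on $\mathcal E_T$. There are finitely many $T$ of each size. Therefore $\Psi_n=R_{\lambda_n}\Lambda_n$ is a compact Markov map.

On $N$ it equals $\lambda_n\varphi_n+(1-\lambda_n)\tau$. Also
\[\Psi_n(t_i)=\lambda_nt_i,\qquad\Psi_n(s)=\lambda_ns,\qquad\Psi_n(s^2-1)=\lambda_n^2(s^2-1).\]
Thus $\B,t_1,t_2,s$ lie in the multiplicative domain of the map $(\Psi_n):\Omega\to\ell^\infty(\Omega)/c_0(\Omega)$, which agrees on them with the diagonal embedding. So $\Psi_n$ converges pointwise in norm to the identity on the C$^*$-algebra they generate.
\end{proof}

By induction every $M_n$ has the Haagerup property. Composing its deformations with $E_{M_n}$ shows that $M$ has it as well.

\subsection*{Showing that $M$ is Connes embeddable}
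Embeddability passes to increasing unions, tensor products, separable subalgebras of ultraproducts, and free products with hyperfinite amalgam \cite[Corollary 4.5]{BDJ08}. It suffices to show that $\Omega$ is embeddable when $N$ is.

In that case $P$ is embeddable, say $P\subset\prod_\U\mathbb M_{d_n}$. Lifting $t_1,t_2$ to unitaries gives actions of $F$ on $\mathbb M_{d_n}$. Let $\Hc_n=\operatorname{span}\{\xi_g:|g|\le n\}$. Extend the isometry $t_i:\Hc_n\cap t_i^{-1}\Hc_n\to\Hc_n$ to an orthogonal operator on $\Hc_n$. Then $F$ acts on $D_n=\mathbb M_{d_n}*\Gamma(\Hc_n)$ through the compact group $G_n=U(d_n)\times O(\Hc_n)$. The algebra $C*\Gamma(\Hc)$ embeds equivariantly in $\prod_\U D_n$, so
\[\Omega\subset\prod_\U(D_n\rtimes F).\]

Sending $d\in D_n$ to the function $h\mapsto h^{-1}\cdot d$ on $G_n$ embeds $D_n\rtimes F$ in $D_n\vt(L^\infty(G_n)\rtimes F)$. The last crossed product is a free product of two amenable algebras over $L^\infty(G_n)$. So $D_n\rtimes F$ is embeddable, and hence so is $\Omega$.

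\subsection*{Showing that $M$ is solid}
A diffuse algebra $L$ is \emph{solid} if its diffuse subalgebras have amenable relative commutants. This passes to corners, and it holds for $M_1$ \cite{Oza04}. If $L$ is not solid, it has a \emph{bad triple} $(p,u,\A)$. This consists of a projection $p\ne0$, a gap tuple $u$ in $pLp$, and a diffuse abelian $\A\subset pLp$ commuting with $u$.

Call a bimodule \emph{mixing} if $\langle a_n\xi b_n,\xi'\rangle\to0$ for all vectors $\xi,\xi'$, whenever $a_n,b_n$ are bounded and $a_n\to0$ weakly. Coarse bimodules are mixing. A diffuse subalgebra has no nonzero central vector in a mixing bimodule.

\begin{lem}\label{mix}
Let $N\subset L$, with $N$ diffuse and solid and $L^2(L)\ominus L^2(N)$ a mixing $N$-bimodule. If $(p,u,\A)$ is a bad triple in $L$, there are unitaries $a_n\in\A$ with $\|E_N(xa_ny)\|_2\to0$ for all $x,y\in L$.
\end{lem}

\begin{proof}
Suppose not. Popa's intertwining theorem \cite[Theorem 2.1]{Pop06a} gives projections $z\in\A$ and $q\in N$, a normal unital homomorphism $\psi:\A z\to qNq$, and a nonzero partial isometry $v\in zLq$ with $av=v\psi(a)$. Put $Q=\A'\cap pLp$, so that $vv^*\in Q$. The algebra $v^*Qv$ commutes with the diffuse algebra $\psi(\A z)$. It lies in $qNq$ by mixing, and is amenable by solidity. So $Q$ has a nonzero amenable direct summand. This is impossible, since $u$ cuts down to a gap tuple in that summand.
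\end{proof}

The following proof is Popa's spectral gap argument \cite{Pop08}. Tensor powers of the bimodule were used in this way in \cite{HS11,Bou12}.

\begin{prop}\label{solid}
Let $N$ be diffuse and solid. Let $\eta$ be a Markov map on $N$ that belongs to a Schatten class on $L^2(N)$. Then $L=\Phi(N,\eta)$ is solid.
\end{prop}

\begin{proof}
The bimodule $H^{\otimes j}$ is generated by the vectors $v=S\otimes x_1S\otimes\cdots\otimes x_{j-1}S$. For these, $\langle avb,v\rangle=\tau(T(a)b)$, where $T$ is a product of $j$ copies of $\eta$ and of bounded operators. For large $j$ the operator $T$ is trace class, so this functional is normal on $N\vt N^{\rm op}$. Thus $H^{\otimes j}$ is coarse for all large $j$.

Let $\tilde L=L*_NL_1$, where $L_1$ is a copy of $L$ with generator $S_1$. Its $L^2$-space is the Fock space of $H\oplus H$. It has automorphisms $\alpha_\theta$ and $\sigma$ fixing $N$, where $\alpha_\theta$ rotates $(S,S_1)$ by the angle $\theta$, and $\sigma$ fixes $S$ and negates $S_1$. So $\sigma\alpha_\theta=\alpha_{-\theta}\sigma$ and $\alpha_{\pi/2}(L)=L_1$. Splitting a tensor at its first letter from the second copy of $H$ gives
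\[\K:=L^2(\tilde L)\ominus L^2(L)\cong L^2(L)\otimes_NH\otimes_NL^2(\tilde L)\]
as $L$-bimodules. As an $N$-bimodule, $L^2(\tilde L)$ is a sum of tensor powers of $H$. Hence $\K^{\otimes_Lm}$ is coarse for large $m$.

If $a_n\in L$ is bounded and weakly null, compactness gives $\|\eta(E_N(xa_ny))\|_2\to0$ for all $x,y\in L$. It follows that $\K$ is a mixing $L$-bimodule. Likewise $L^2(L)\ominus L^2(N)=H\otimes_NL^2(L)$ is a mixing $N$-bimodule.

Suppose $(p,u,\A)$ is a bad triple in $L$. Let $\theta_n\to0$, let $a_n\in\A$ be unitaries, and put
\[y_n=p\big(\alpha_{\theta_n}(a_n)-E_L\alpha_{\theta_n}(a_n)\big)p\in\K.\]
Then $\|y_n\|\le2$ and $\|[y_n,u_j]\|_2\to0$. For $m$ a power of $2$, the alternating tensor $y_n\otimes y_n^*\otimes\cdots\otimes y_n^*\in\K^{\otimes_Lm}$ also asymptotically commutes with $u$. Its norm is at least $\|y_n\|_2^m$, by repeated use of $\|\xi\otimes\bar\xi\|\ge\|\xi\|^2$. Taking $m$ large, \eqref{gap} forces $\|y_n\|_2\to0$.

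We have $\alpha_{\theta_n}(p)\to p$, and for $a\in L$,
\[\|\alpha_{2\theta}(a)-a\|_2=\|\alpha_\theta(a)-\sigma\alpha_\theta(a)\|_2\le2\|\alpha_\theta(a)-E_L\alpha_\theta(a)\|_2.\]
So $\alpha_\theta\to\mathrm{id}$ uniformly on the unitaries of $\A$. Take $\theta=\pi/2^l$ small, and consider the element of least norm in the closed convex hull of the $a^*\alpha_\theta(a)$. Its polar part is a partial isometry $v\ne0$ in $p\tilde L\alpha_\theta(p)$ with $av=v\alpha_\theta(a)$ for all $a\in\A$. By mixing, $vv^*\in L$. Hence $\alpha_\theta(\sigma(v)^*v)$ is a nonzero partial isometry with the same property for $2\theta$. So we may assume $\theta=\pi/2$.

Now take $a_n$ from Lemma \ref{mix}. As an $L$--$L_1$ bimodule, $L^2(\tilde L)$ has the form $L^2(L)\otimes_N\K_0\otimes_NL^2(L_1)$. Therefore $\|v\|_2^2=\langle a_nv\,\alpha_{\pi/2}(a_n)^*,v\rangle\to0$, a contradiction.
\end{proof}

Each step of the construction consists of three such extensions. Indeed, $N*_A(A\vt L(\mathbb Z))\cong\Phi(N,E_A)$, and $E_A$ has finite rank when $A$ is finite dimensional. Next, the $s(\xi_g)=gsg^{-1}$ form a semicircular family free from $C$. Expanding moments over noncrossing pairings shows that $s$ is a $P$-valued semicircular element with covariance
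\[\eta(cg)=\tau(c)\rho^{|g|}g\qquad(c\in C,\ g\in F).\]
Thus $\Omega=\Phi(P,\eta)$. For $\rho<1$, this $\eta$ lies in the Schatten class of exponent $r$ as soon as $3\rho^r<1$. By induction, every $M_n$ is solid.

Finally, suppose that $(p,u,\A)$ is a bad triple in $M$, with $u$ of length $k$. By Lemmas \ref{coarse} and \ref{mix}, there are unitaries $a_n\in\A$ with $\|E_{M_n}(a_n)\|_2\le1/n$. Apply \eqref{gap} to the tuple $E_{M_n}(u)$ and the vector $a_n-E_{M_n}(a_n)$. In the limit we get $k\tau(p)\le\nu(u)\tau(p)$, which is false. So $M$ is solid.

\subsection*{Passing solidity to the ultrapower}
The next theorem does not depend on the construction. Case 1 of its proof follows Proposition 7 of \cite{Oza04}. Case 2 adapts the classical method of converging inner perturbations.

\begin{main}\label{A}
Let $N$ be a solid II$_1$ factor and $Q\subset N$ a von Neumann subalgebra. If $Q'\cap N^\U$ is diffuse, then $Q$ is amenable. That is, solidity and $\omega$-solidity are equivalent.
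\end{main}

\begin{proof}
Suppose $Q$ is not amenable. Passing to a corner, we get a gap tuple $u=(u_1,\dots,u_k)$ in $N$ whose commutant $\Cc$ in $N^\U$ is diffuse. Put $\Delta(x)=\sum_j\|[x,u_j]\|_2$, and let $V_\delta$ be the set of unitaries $v\in N$ with $\Delta(v)<\delta$. Let $Z$ be the center of $\Cc$. For $z=(z_n)\in Z$ we have
\begin{equation}\label{unif}
\lim_{\delta\to0}\ \lim_{n\to\U}\ \sup_{v\in V_\delta}\|[v,z_n]\|_2=0,
\end{equation}
since otherwise a diagonal choice gives a unitary of $\Cc$ not commuting with $z$.

Put $N_0=\Cc'\cap N$, which contains $u$. We claim that $Z\subset N_0^\U$. For $x\in N$, let $K_\delta$ be the closed convex hull of $\{vxv^*:v\in V_\delta\}$, and let $x_\delta$ be its element of least $2$-norm. The $K_\delta$ decrease as $\delta\to0$, so $x_\delta$ converges to some $\bar x\in\bigcap K_\delta$. For $v\in V_\delta$ we have $v\bar xv^*\in K_{2\delta}$, and therefore
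\[\|v\bar xv^*-x_{2\delta}\|_2^2\le\|\bar x\|_2^2-\|x_{2\delta}\|_2^2\longrightarrow0.\]
Hence $\bar x\in N_0$. Moreover $\|x-\bar x\|_2\le\sup_{v\in V_\delta}\|[v,x]\|_2$ for every $\delta$. The claim now follows from \eqref{unif}.

\emph{Case 1: $Z$ has a diffuse part, of trace $t>0$.} Fix $\varepsilon>0$. The algebra $Z$ lies in $N_0^\U$ and commutes with $N_0$. So we can successively lift partitions of unity from $Z$ to mutually commuting finite dimensional abelian algebras $B_m\subset N_0$ such that:
\begin{itemize}
\item $\|u_j-E_{B_m'\cap N}(u_j)\|_2\le\varepsilon2^{-m}$ for all $j$;
\item one minimal projection of $B_m$ has trace at most $1-t+1/m$, and all the others have trace at most $1/m$.
\end{itemize}
Let $\A=\bigvee_mB_m$. Its diffuse part has a unit $q$ with $\tau(q)\ge t$, and $\|u_j-E_{\A'\cap N}(u_j)\|_2\le\varepsilon$. By solidity, the elements $x_j=E_{\A'\cap N}(u_j)q$ lie in an amenable algebra with unit $q$. Thus
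\[\nu(u)\ge\nu(x)\ge k(1-\varepsilon/\sqrt t)^2,\]
which is false for small $\varepsilon$.

\emph{Case 2: $Z$ is atomic.} Let $z=(z_n)$ be a minimal projection of $Z$, with each $z_n$ a projection. Let $y=E_N(z)$, the weak limit of the $z_n$. Using \eqref{unif}, choose $m(n)$ so that $z'=(z_{m(n)})$ belongs to $Z$ and $|\tau(z_nz_{m(n)})-\tau(z_ny)|\le1/n$. Then $\tau(zz')=\|y\|_2^2>0$. Minimality gives $zz'=z$, so $\|y\|_2=\|z\|_2$ and $z\in N$. Cutting by $z$, we may assume that $\Cc$ is a II$_1$ factor.

An \emph{$m$-partition} is an ordered partition of $1$ into $2^m$ projections of equal trace. Any two $m$-partitions in $\Cc$ are unitarily conjugate in $\Cc$. Hence there is $\delta_m>0$ such that any two $m$-partitions in $N$ whose projections satisfy $\Delta\le\delta_m$ are conjugate by a unitary in $V_{2^{-m}}$. Indeed, a sequence of counterexamples would give two $m$-partitions in $\Cc$. A unitary conjugating them lifts to approximate conjugacies, and unitaries close to $1$ make these exact.

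Put $\delta_0=1$. Lift from $\Cc$ an $m$-partition $\mathcal P_m$ in $N$ whose projections satisfy $\Delta\le\min(\delta_m,\delta_{m-1}/2,4^{-m})$. Choose $w_m\in V_{2^{-m}}$ carrying the sums of consecutive pairs in $\mathcal P_{m+1}$ to $\mathcal P_m$. Put $W_m=w_1\cdots w_{m-1}$. The partitions $W_m\mathcal P_mW_m^*$ refine one another and generate a diffuse algebra $\A$.

Each sequence $W_mu_jW_m^*$ is Cauchy in $2$-norm. Its limit $u_j'$ commutes with $\A$, because every sum of projections from $\mathcal P_m$ has $\Delta\le2^{-m}$. The tuple $u'$ has the same $*$-distribution as $u$, so it generates a nonamenable algebra. This contradicts solidity.
\end{proof}

\subsection*{Proving that there is a single orbit}
Let $u,v\in M$ be unitaries and $\varepsilon>0$. Approximate them by unitaries in some $M_n$, and approximate those by linear combinations of $2^k$ orthogonal projections of equal trace. Since $M_n$ is a factor, $u$ and $v$ are within $\varepsilon$ in $2$-norm of unitaries in $wZ_kw^*$ and $w'Z_kw'^*$, for one of our triples $(w,w',k)$. That triple is used at steps with $\rho$ arbitrarily close to $1$.

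Let $\mu$ be the semicircle law and $f(x)=\exp(2\pi i\,\mu((-\infty,x]))$. Then $f$ is $2$-Lipschitz, and $f(s)$ is a Haar unitary. By \eqref{handle}, a late enough step gives Haar unitaries $t_1,f(s),t_2$ such that
\[[u,t_1],\qquad[t_1,f(s)],\qquad[f(s),t_2],\qquad[t_2,v]\]
all have $2$-norm at most $2\varepsilon$. Applying this to lifts, we can join any two unitaries of $M^\U$ by an exact chain of this form.

The existence of approximate chains is a first order property. It fails for the two generators of $L(\mathbb F_2)$ by 1-bounded entropy theory \cite{Hay18}, as explained in \cite{GKEP25}. Also, the Haagerup property excludes diffuse subalgebras with relative property (T) \cite{Pop06b}. Together with the previous sections, this proves the following.

\begin{main}\label{B}
There is a separable non Gamma II$_1$ factor $M$ such that:
\begin{enumerate}
\item $M$ has the Haagerup property, and so has no diffuse subalgebra with relative property (T);
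\item $M$ is solid, and even $\omega$-solid;
\item $M$ is Connes embeddable;
\item for all unitaries $u,v\in M^\U$ there are Haar unitaries $w_1,w_2,w_3\in M^\U$ with
\[[u,w_1]=[w_1,w_2]=[w_2,w_3]=[w_3,v]=0.\]
\end{enumerate}
In particular, $M$ has a single sequential commutation orbit and commutation diameter at most $4$, and it is not elementarily equivalent to $L(\mathbb F_2)$.
\end{main}

The condition $\rho<1$ was used only for solidity. So the exact handles of \cite{GKEP25}, attached to our finite dimensional subalgebras, also give a non Gamma factor satisfying (1), (3) and (4).

\end{document}
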